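\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\wM}{\widetilde{M}}

\subjclass[2020]{53C55, 32J18, 53D20, 14M25}
\keywords{locally conformally K\"ahler structure, Lee class, global spherical shell, toric bundle, cubic number field}

\begin{document}

\title[LcK manifolds with a unique Lee class]{LcK manifolds with infinite cyclic fundamental group and a unique Lee class}
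\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact locally conformally K\"ahler manifolds from torus bundles on which a group of algebraic units acts by homotheties. In every complex dimension $n\ge 6$ we obtain examples with fundamental group $\mZ$ which have only one Lee class and contain no global strongly pseudoconvex hypersurface. In particular, the analogue of the global spherical shell conjecture fails for lcK manifolds of higher dimension. These manifolds, as well as a second family which exists in every dimension $n\ge3$, cannot be reached from lcK manifolds with potential, Kato manifolds or Oeljeklaus--Toma manifolds by deformations, bimeromorphic maps and finite unramified coverings.
\end{abstract}
\maketitle

\section{Introduction}

A locally conformally K\"ahler (lcK) structure on a complex manifold $(M,J)$ consists of a positive $(1,1)$-form $\Omega$ and a closed $1$-form $\theta$ satisfying $\di\Omega=\theta\wedge\Omega$. Equivalently, some covering of $M$ carries a K\"ahler metric for which the deck transformations are homotheties. The homothety factors are recorded by the cohomology class of $\theta$, called the Lee class, and the structure is said to be strict if this class is non-zero.

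The theory of compact strict lcK manifolds is built around three families: the manifolds with potential \cite{book}, which include the Vaisman manifolds, the Kato manifolds \cite{k1,br,iopr}, and the Oeljeklaus--Toma manifolds \cite{ot}. As L. Ornea and M. Verbitsky point out in \cite{ovb}, in dimension at least three these families and their blow-ups account for the known examples. Several conjectures were first checked on this list and have recently been proved in general, such as the non-existence of balanced metrics \cite{go,psy}. A basic question is whether the list is essentially complete.

The list displays two opposite types of behaviour. Manifolds with potential and Kato manifolds arise from holomorphic contractions, and contain a strongly pseudoconvex hypersurface with connected complement. Their Lee classes can be varied: on a Vaisman-type manifold they fill an open half-space, by a theorem of K. Tsukada \cite{ts} revisited by F. Madani, A. Moroianu and M. Pilca \cite{mmp}, and the same holds on manifolds with potential \cite{ovl}. An lcK Oeljeklaus--Toma manifold, on the other hand, is aspherical and has a single Lee class \cite{io}. For surfaces with $b_1=1$, V. Apostolov and G. Dloussky \cite{ad} proved that the Lee classes of the locally conformally symplectic forms taming $J$ make up an open set, unless the minimal model is an Inoue--Bombieri surface. Moreover, the global spherical shell conjecture implies that every compact complex surface with fundamental group $\mZ$ comes from a contraction of the ball.

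In this paper we show that this picture breaks down in higher dimension. For every $n\ge6$ and every cubic field with one real place, we construct a compact lcK manifold of dimension $n$ with fundamental group $\mZ$, which has exactly one Lee class and contains no strongly pseudoconvex hypersurface with connected complement. No sequence of deformations, bimeromorphic maps and finite unramified coverings links it to one of the three families (see Theorem~\ref{main}).

As in \cite{mmp}, our tool is the Hamiltonians of holomorphic Killing vector fields. The difference is that our vector fields only exist on the K\"ahler covering, where they generate a torus which the deck group normalizes without centralizing it. After some preliminaries, we prove in Section~\ref{sectcut} a general existence result for such structures (Theorem~\ref{cut}). It consists in cutting a non-compact K\"ahler manifold along a self-similar polyhedron with infinitely many facets. The local ingredients are classical: the symplectic description of toric K\"ahler manifolds \cite{de,le,gu,ab} and its extension to toric bundles \cite{acgt}.

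Section~\ref{sectmain} contains the main result. We apply Theorem~\ref{cut} to a torus bundle over an abelian threefold with an automorphism of positive entropy. The Chern forms of this bundle all vanish along one complex eigendirection of the automorphism, and it is this direction which fixes the Lee class. A Kummer construction then reduces the fundamental group to $\mZ$.

Finally, taking the base of the bundle to be a point, we obtain lcK manifolds of any dimension $n\ge3$ with fundamental group $\mZ^r$, for $2\le r\le n-1$ (Theorem~\ref{second}). The above list is thus already incomplete for threefolds.

\section{Preliminaries on lcK and toric manifolds}

Let $\Gamma$ be a discrete group acting freely, properly, cocompactly and holomorphically on a connected K\"ahler manifold $(Y,\omega)$. Assume that
\begin{equation}\label{hom}
\gamma^*\omega=\chi(\gamma)\,\omega,\qquad\text{for all }\gamma\in\Gamma,
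\end{equation}
for some character $\chi\colon\Gamma\to\mR_{>0}$. A partition of unity provides a function $\varphi$ with $\gamma^*\varphi=\varphi+\log\chi(\gamma)$. Then $(e^{-\varphi}\omega,-\di\varphi)$ is an lcK structure on $Y/\Gamma$, which is strict if $\chi$ is non-trivial. Conversely, every lcK structure on a compact manifold $M$ arises in this way from the universal covering $\wM$, and its Lee class and the character $\chi$ of $\pi_1(M)$ determine each other. The same correspondence holds between locally conformally symplectic (lcs) forms taming $J$ on $M$ and closed forms taming $J$ on $\wM$ which satisfy \eqref{hom}.

Following M. Kato \cite{k1,k2}, a compact connected strongly pseudoconvex real hypersurface of $M$ is called \emph{global} if its complement is connected. A global spherical shell is a neighbourhood of such a hypersurface which is biholomorphic to a neighbourhood of the unit sphere of $\mC^n$, the hypersurface corresponding to the sphere. A Kato manifold is a compact complex manifold containing a global spherical shell.

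\begin{defn}
Let $n\ge3$. Two compact connected complex $n$-manifolds are \emph{related} if they can be joined by a finite chain of such manifolds, in which any two consecutive terms are bimeromorphic, or homotopy equivalent, or such that one is a finite unramified covering of the other. A compact complex $n$-manifold is \emph{classical} if it is an lcK manifold with potential, a Kato manifold or an Oeljeklaus--Toma manifold.
\end{defn}

In particular, deformation equivalent manifolds are related. We will distinguish our examples from the classical ones by the following invariant. Assume that $\pi_1(M)$ is virtually infinite cyclic and let $\gamma\in\pi_1(M)$ have infinite order. We denote by
\[\cE(M)\subset\mR^*/\mQ^*\]
the set of classes of the numbers $\log|\nu|$, where $\nu$ is an eigenvalue of $\gamma_*$ on $H_2(\wM,\mC)$ with $|\nu|\neq1$. This set is unchanged when $\gamma$ is replaced by a non-zero power, so it does not depend on $\gamma$. It is finite, because $H_2(\wM,\mC)$ is a finitely generated module over the principal ideal domain $\mC[\gamma,\gamma^{-1}]$.

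\begin{lemma}\label{invariant}
$(i)$ Related manifolds have commensurable fundamental groups. If these groups are virtually infinite cyclic, the manifolds have the same set $\cE$.

$(ii)$ The fundamental group of a classical manifold $M$ is not virtually $\mZ^2$. If it is virtually infinite cyclic, then $\cE(M)=\emptyset$.
\end{lemma}

\begin{proof}
$(i)$ This is clear for homotopy equivalences and finite coverings. By the weak factorization theorem \cite[Theorem 0.3.1]{akmw}, a bimeromorphic map between compact complex manifolds is a composition of blow-ups and blow-downs with smooth centres. The blow-up $M'$ of $M$ along a submanifold $Z$ of codimension at least $2$ has the same fundamental group as $M$, and there is an equivariant isomorphism
\[H_2(\wM',\mC)\simeq H_2(\wM,\mC)\oplus H_0(\widetilde Z,\mC),\]
where $\widetilde Z$ is the preimage of $Z$ in $\wM$. Since $\gamma$ permutes a basis of the last summand, its e eigenvalues there are roots of unity.

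$(ii)$ The fundamental group of an Oeljeklaus--Toma manifold is the semidirect product of a ring of algebraic integers with an infinite group of units, so it is not virtually abelian. A Kato manifold is a deformation of a modification of a primary Hopf manifold \cite{k1}. The latter has fundamental group $\mZ$ and universal covering $\mC^n\setminus\{0\}$, so $(i)$ applies.

An lcK manifold with potential is diffeomorphic to a Vaisman manifold \cite[Theorem 16.21]{book}, so we may finally assume that $M$ is Vaisman, \emph{i.e.} that its Lee form is parallel. All finite coverings of $M$ then have odd first Betti number \cite{v}, which rules out $\mZ^2$. Moreover, $\wM$ is a Riemannian product $\mR\times\Sigma$, and $\pi_1(M)$ acts by translations on $\mR$ and by isometries on $\Sigma$. If $\pi_1(M)$ is virtually infinite cyclic, the first action has finite kernel and discrete image, so $\Sigma$ is compact. The action on $H_2(\wM,\mC)=H_2(\Sigma,\mC)$ thus preserves a norm.
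\end{proof}

We now recall some toric geometry. Let $\Lambda$ be a lattice in a real vector space $\ft$ of dimension $m$, let $\mT:=\ft/\Lambda$, and let $\cU\subset\ft^*$ be an open set. The linear part of an affine function on $\ft^*$ is an element of $\ft$.

\begin{defn}
A \emph{Delzant domain} in $\cU$ is a convex set $P$, closed in $\cU$ and with non-empty interior $P^\circ$, which is defined near each of its points by inequalities $\ell_1\ge0,\dots,\ell_k\ge0$, where the $\ell_i$ are affine functions vanishing at that point, whose linear parts can be completed to a basis of $\Lambda$. We call $\ell_1,\dots,\ell_k$ the \emph{active} functions at the point.
\end{defn}

Each facet $F$ of $P$ is the zero set in $P$ of a unique affine function $\ell_F$ which is non-negative on $P$ and has primitive linear part in $\Lambda$. Let $V$ be the space obtained from $P\times\mT$ by collapsing, over each point of $P$, the subtorus spanned by the linear parts of the active functions. Then $V$ is a smooth $\mT$-manifold, and $\omega_V:=\langle\di\xi\wedge\di t\rangle$, where $(\xi,t)\in P\times\mT$, is a symplectic form on it (cf. \cite{de,le}).

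Explicitly, let us complete $x_1:=\ell_1,\dots,x_k:=\ell_k$ to affine coordinates whose linear parts form a basis of $\Lambda$, and let $t_1,\dots,t_m$ be the corresponding coordinates on $\mT$. A chart of $V$ is then given by
\[z_j:=\sqrt{x_j/\pi}\;e^{2\pi it_j}\quad(j\le k),\qquad (x_j,t_j)\quad(j>k),\]
and in this chart
\begin{equation}\label{omV}
\omega_V=\frac i2\sum_{j\le k}\di z_j\wedge\di\bar z_j+\sum_{j>k}\di x_j\wedge\di t_j.
\end{equation}
The projection $\mu\colon V\to P$ is proper. If $P$ has a vertex, then $V$ is simply connected. Indeed, the complement of $P^\circ\times\mT$ has real codimension $2$, so every loop is homotopic to a loop in a $\mT$-orbit, and the orbits can be deformed to a fixed point.

The next lemma is the local part of the Guillemin--Abreu description of toric K\"ahler metrics \cite{gu,ab}. We include the proof, since our $V$ is not compact.

\begin{lemma}\label{ga}
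Let $G$ be a function on $P$ which, near each point, has the form
\begin{equation}\label{bdry}
G=\frac1{4\pi}\sum_{j=1}^k\ell_j\log\ell_j+H,
\end{equation}
where the $\ell_j$ are the active functions and $H$ is smooth with positive definite Hessian. Then $V$ has a $\mT$-invariant complex structure for which $\omega_V$ is K\"ahler and the map
\[w\colon P^\circ\times\mT\to(\ft\otimes\mC)/i\Lambda,\qquad w(\xi,t):=\di G_\xi+it,\]
is a local biholomorphism.
\end{lemma}

\begin{proof}
On $P^\circ$ the Hessian of $G$ is positive definite; let $(G^{jl})$ be its inverse. The map $w=y+it$ is therefore a local diffeomorphism, and $\omega_V=\sum G^{jl}\di y_j\wedge\di t_l$ is a positive $(1,1)$-form for the induced complex structure. In the above chart, the functions $\zeta_j:=e^{2\pi w_j}$ read
\[\zeta_j=\sqrt{\pi e}\;z_j\,e^{2\pi\partial_jH}\quad(j\le k),\qquad\zeta_j=e^{2\pi(\partial_jH+it_j)}\quad(j>k),\]
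so they are smooth. At a point where $z_1=\dots=z_k=0$, the forms $\di x_1,\dots,\di x_k$ vanish and the matrix $(\partial_j\partial_lH)_{j,l>k}$ is positive definite. Hence the $\zeta_j$ are local coordinates near this point. They extend the complex structure, and \eqref{omV} is positive at the point.
\end{proof}

\section{LcK structures on quotients of toric bundles}\label{sectcut}

Let $X$ be a compact connected complex manifold, possibly a point, and let $\omega_0$ be a closed real $(1,1)$-form on $X$. Let $p\colon N\to X$ be a principal $\mT$-bundle with a connection form $\vartheta\in\Omega^1(N,\ft)$ whose curvature $c$, defined by $\di\vartheta=p^*c$, is of type $(1,1)$.

We consider a discrete group $\Gamma$, a non-trivial character $\chi\colon\Gamma\to\mR_{>0}$, a representation $A\colon\Gamma\to\mathrm{GL}(\Lambda)$, and an action of $\Gamma$ on $N$ which covers a holomorphic action on $X$ and satisfies
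\begin{equation}\label{equiv}
\gamma(x\cdot t)=\gamma(x)\cdot A_\gamma t,\qquad\gamma^*\vartheta=A_\gamma\vartheta,\qquad\gamma^*\omega_0=\chi(\gamma)\,\omega_0.
\end{equation}
We let $\Gamma$ act on $\ft^*$ by
\begin{equation}\label{act}
\gamma\xi:=\chi(\gamma)\,\xi\circ A_\gamma^{-1}.
\end{equation}
For a function $f$ on a subset of $\ft^*$ we write $f^\gamma:=\chi(\gamma)\,f\circ\gamma^{-1}$. If $\ell$ is affine with linear part $v$, then $\ell^\gamma$ is affine with linear part $A_\gamma v$. Thus the action \eqref{act} preserves the Delzant condition, although it does not preserve the dual lattice.

\begin{defn}\label{adm}
Let $\cU\subset\ft^*$ be an invariant open set on which $\Gamma$ acts freely and properly. A $\Gamma$-invariant convex set $Q$, closed in $\cU$ and with non-empty interior $Q^\circ$, is called \emph{admissible} if:
\begin{enumerate}
\item[(a)] $Q/\Gamma$ is compact, and $\partial Q:=Q\setminus Q^\circ$ is non-empty and contains no segment;
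\item[(b)] there is a function $G_0\in\mathcal C^\infty(\cU)$ with $G_0^\gamma=G_0$ for all $\gamma$, whose Hessian is positive definite at every point of $Q$;
\item[(c)] the form $\omega_0+\langle\xi,c\rangle$ is positive on $X$ for every $\xi\in Q$.
\end{enumerate}
\end{defn}

For the rest of this section we fix an admissible set $Q$. A compact subset of $\cU$ will be called \emph{small} if it is disjoint from all its images under $\Gamma\setminus\{1\}$. Points are small and, by properness, every small set has a small neighbourhood.

\begin{lemma}\label{poly}
There exists a $\Gamma$-invariant Delzant domain $P\subset Q$ which has at least one vertex and whose facets are all small.
\end{lemma}

\begin{proof}
We first construct a rational polyhedron. Fix $\xi_*\in Q^\circ$. Given $\xi_0\in\partial Q$, let $B$ be a small closed ball centred at $\xi_0$ and disjoint from the orbit $\Gamma\xi_*$. There is a non-constant affine function, non-negative on $Q$, which vanishes at $\xi_0$. Its zero set in $Q$ is a convex subset of $\partial Q$, hence equals $\{\xi_0\}$ by (a). In particular this function is positive on the compact set $Q\cap\partial B$. Perturbing it, we obtain an affine function $\ell$ with linear part in $\Lambda\otimes\mQ$, such that
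\[\ell(\xi_0)<0\qquad\text{and}\qquad\ell>0\ \text{ on }Q\cap\partial B.\]
By convexity, the cap $Q\cap\{\ell\le0\}$ is contained in $B$.

Since $\partial Q/\Gamma$ is compact, there are finitely many such functions $\ell_1,\dots,\ell_s$ for which the sets $\{\ell_j^\gamma<0\}$ cover $\partial Q$. We set
\[P_0:=\{\xi\in Q\ |\ \ell_j^\gamma(\xi)\ge0\text{ for all }j\text{ and }\gamma\}.\]
The caps form a locally finite family in $\cU$. Hence $P_0$ is an invariant convex subset of $Q^\circ$, closed in $\cU$, which contains a neighbourhood of $\xi_*$ and is locally defined by finitely many inequalities with rational linear parts. It has a facet, because a segment from $\xi_*$ to $\partial Q$ leaves $P_0$. Every proper face lies in a cap, so it is a small polytope. In particular $P_0$ has vertices. There are finitely many faces modulo $\Gamma$.

It remains to make the normal cones regular. Let $F$ be a proper face of $P_0$, and let $v\in\Lambda$ be a primitive vector in the relative interior of its normal cone. There is an affine function $\ell$ with linear part $v$, non-negative on $P_0$, whose zero set in $P_0$ is $F$. By convexity, for $\delta>0$ close to $0$ the set $P_0\cap\{\ell\le\delta\}$ lies in any prescribed neighbourhood of $F$. We may thus assume that it is small, avoids $\Gamma\xi_*$, and contains no vertices other than those of $F$.

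As for polytopes, imposing the inequality $\ell\ge\delta$ replaces the normal fan by its star subdivision at $v$. We impose all the inequalities $(\ell-\delta)^\gamma\ge0$ at once. The regions which are removed are pairwise disjoint, so the subdivisions at the vectors $A_\gamma v$ affect disjoint sets of cones. The resulting set has all the properties of $P_0$ listed above.

We now apply the usual resolution procedure \cite[Section 11.1]{cls}, one orbit of cones at a time. Subdividing each of the original cones at an interior vector, by decreasing order of dimension, makes the fan simplicial. Next, if the maximal cones are not all regular, we choose one of largest multiplicity and subdivide at a non-zero primitive lattice point of its half-open fundamental parallelepiped. Every maximal cone containing this point is replaced by cones of smaller multiplicity. As there are finitely many orbits of cones, the process terminates with a Delzant domain.
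\end{proof}

From now on $P$ is given by Lemma~\ref{poly}, and $(V,\omega_V)$ is the associated symplectic manifold.

\begin{lemma}\label{fibre}
There is a $\mT$-invariant complex structure on $V$ for which $\omega_V$ is K\"ahler and the maps $\gamma[\xi,t]:=[\gamma\xi,A_\gamma t]$ are holomorphic. They satisfy $\gamma^*\omega_V=\chi(\gamma)\,\omega_V$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely on the set of facets. Let $F_1,\dots,F_q$ represent the orbits, and let $\rho_j\in\mathcal C^\infty(\cU)$ have compact support and be equal to $1$ near $F_j$. The sum
\[G_1:=\frac1{4\pi}\sum_{j=1}^q\sum_{\gamma\in\Gamma}\bigl(\rho_j\,\ell_{F_j}\log\ell_{F_j}\bigr)^\gamma\]
is locally finite on $P$, and $G_1^\gamma=G_1$. The term indexed by $(j,\gamma)$ is smooth away from the facet $F:=\gamma F_j$, and near $F$ it equals $\ell_F\log\ell_F-\ell_F\log\chi(\gamma)$. Hence $G_1$ has the form \eqref{bdry} near every point, with a smooth remainder $H_1$ which need not be convex.

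We cover a compact subset of $P$ meeting all orbits by finitely many compact neighbourhoods on which such an expression holds. By (b), for $C$ large the Hessian of $CG_0+H_1$ is positive definite on each of them. Since $\ell\log\ell$ is smooth and convex where $\ell>0$, the function $G:=CG_0+G_1$ satisfies the hypothesis of Lemma~\ref{ga} at all points of these neighbourhoods. As $G^\gamma=G$, it does so everywhere, and we obtain a complex structure on $V$.

The map $\gamma$ is smooth, since in corresponding charts it multiplies the $z_j$ by $\sqrt{\chi(\gamma)}$ and the remaining $x_j$ by $\chi(\gamma)$. The relation $\gamma^*\omega_V=\chi(\gamma)\omega_V$ follows from \eqref{act}. Finally, differentiating $G(\gamma\xi)=\chi(\gamma)G(\xi)$ gives $\di G_{\gamma\xi}=A_\gamma\,\di G_\xi$. Thus $w\circ\gamma=A_\gamma w$, so $\gamma$ is holomorphic on $P^\circ\times\mT$, and hence on $V$.
\end{proof}

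Let $Y:=N\times_\mT V$ be the associated bundle over $X$. We again denote by $\mu\colon Y\to P$ the induced map, and we identify the dense open set $\mu^{-1}(P^\circ)$ with $N\times P^\circ$. The connection splits $TY$ into a horizontal and a vertical part. We define $J$ on $Y$ as the direct sum of the complex structures of $X$ and of $V$.

\begin{theorem}\label{cut}
The almost complex structure $J$ is integrable, and the form
\begin{equation}\label{omega}
\omega:=p^*\omega_0+\omega_V+\di\langle\mu,\vartheta\rangle
\end{equation}
descends from $N\times V$ to a K\"ahler form on $Y$. The diagonal action of $\Gamma$ on $Y$ is holomorphic, free, proper and cocompact, and satisfies \eqref{hom}. Consequently $Y/\Gamma$ is a compact strict lcK manifold of dimension $\dim_\mC X+\dim\mT$. Moreover, $\pi_1(Y)\simeq\pi_1(X)$.
\end{theorem}

\begin{proof}
On $N\times P^\circ$, the $(1,0)$-forms are spanned by those of $X$ and by the components of $\di y+i\vartheta$, where $y(\xi):=\di G_\xi\in\ft$. The differential of the latter form is $ip^*c$, which has no $(0,2)$-part. Hence $J$ is integrable on a dense open set, and thus everywhere.

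On the dense subset $N\times P^\circ\times\mT$ of $N\times V$ we have
\[\omega=p^*\omega_0+\langle\xi,p^*c\rangle+\langle\di\xi\wedge(\vartheta+\di t)\rangle.\]
This is basic for the action $(x,\xi,t)\mapsto(x\cdot s,\xi,t-s)$ of $\mT$, so $\omega$ descends to a closed form on $Y$. By \eqref{omega}, the horizontal and vertical spaces are orthogonal for $\omega$ at every point of $Y$, and the restrictions of $\omega$ to them are $\omega_0+\langle\mu,c\rangle$ and $\omega_V$. Both are positive $(1,1)$-forms, by (c) and Lemma~\ref{fibre}.

By \eqref{equiv}, the formula $\gamma[x,v]:=[\gamma x,\gamma v]$ defines an action on $Y$ which preserves the splitting of $TY$, so it is holomorphic. Each of the three terms of \eqref{omega} is multiplied by $\chi(\gamma)$, in view of \eqref{equiv}, \eqref{act} and Lemma~\ref{fibre}. The map $\mu\colon Y\to P$ is proper and equivariant, and the action on $P$ is free, proper and cocompact, so the same is true on $Y$. The last assertion holds because the fibre $V$ is simply connected.
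\end{proof}

\section{LcK manifolds with a unique Lee class}\label{sectmain}

We now look for data in which the Chern forms $\langle\xi,c\rangle$ are never positive, so that $\omega_0$ is needed in condition (c). The character $\chi$ is then imposed by \eqref{equiv}.

Let $n\ge6$ and let $K$ be a cubic number field with exactly one real place. Its ring of integers $\cO$ is a lattice in the algebra $K_\mR:=K\otimes\mR\simeq\mR\oplus\mC$, whose elements are written $a=(a_1,a_2)$. We consider on $K_\mR$ the symmetric bilinear operation
\[a\times b:=(a_2\bar b_2+\bar a_2b_2,\ a_1\bar b_2+\bar a_2b_1).\]
For $a\in\cO\setminus\{0\}$ we have $\frac12\,a\times a=\mathrm N_{K/\mQ}(a)/a\in\cO$. By polarization, $a\times b\in\cO$ for all $a,b\in\cO$.

By Dirichlet's theorem, there is a unit $u\in\cO$ with $\lambda:=u_1>1$. Replacing it by a power, we may assume that $u\equiv1$ modulo $2\cO$. Its norm $\lambda|u_2|^2$ equals $1$, whence
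\begin{equation}\label{cross}
(ua)\times(ub)=u^{-1}(a\times b).
\end{equation}

We set $\ft:=K_\mR\oplus\mR^{n-6}$ and $\Lambda:=\cO\oplus\mZ^{n-6}$, and we regard $a\times b$ as an element of the first summand of $\ft$. The product
\begin{equation}\label{law}
(a,b,t)(a',b',t'):=(a+a',\ b+b',\ t+t'-a\times b'+b\times a')
\end{equation}
makes $K_\mR\oplus K_\mR\oplus\ft$ a nilpotent Lie group, in which $\cO\oplus\cO\oplus\Lambda$ is a cocompact lattice. Let $N$ be the quotient by the left action of this lattice. It is a principal $\mT$-bundle over
\[X:=(K_\mR\oplus K_\mR)/(\cO\oplus\cO),\]
which we view as a complex torus of dimension $3$ by setting $J(a,b):=(-b,a)$. The left-invariant form
\[\vartheta:=\di t+a\times\di b-b\times\di a\]
is a connection form on $N$. Its curvature is given by
\[c\bigl((a,b),(a',b')\bigr)=2(a\times b'-a'\times b),\]
and is $J$-invariant because $\times$ is symmetric. We finally put $\omega_0:=\di a_1\wedge\di b_1$.

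Let $A\in\mathrm{GL}(\Lambda)$ act by $u^{-1}$ on $\cO$ and trivially on $\mZ^{n-6}$. By \eqref{cross}, the map
\[\gamma(a,b,t):=(ua,ub,At)\]
is a group automorphism preserving the lattice. It generates an action of $\Gamma:=\mZ$ on $N$ which satisfies \eqref{equiv} with $\chi(\gamma)=\lambda^2$. The induced automorphism of $X$ has positive entropy; automorphisms of this kind were used by K. Oguiso and T. T. Truong \cite{ogt} for a different purpose.

We write the elements of $\ft^*$ as $\xi=(\xi_1,\xi_2,\xi_3)\in\mR\oplus\mC\oplus\mR^{n-6}$, with $\xi(t)=\xi_1t_1+\mathrm{Re}(\xi_2t_2)+\xi_3\cdot t_3$. The action \eqref{act} becomes
\begin{equation}\label{weights}
\gamma\xi=(\lambda^3\xi_1,\ \lambda^2u_2\,\xi_2,\ \lambda^2\xi_3),\qquad\text{where }|\lambda^2u_2|=\lambda^{3/2}.
\end{equation}
It is free and proper on $\cU:=\{\xi_1>0\}$.

\begin{lemma}\label{data}
The set $Q:=\{\xi\in\cU\ |\ 2|\xi_2|^2+|\xi_3|^{3/2}\le\xi_1\}$ is admissible.
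\end{lemma}

\begin{proof}
By \eqref{weights}, $Q$ is invariant, and its compact subset defined by $1\le\xi_1\le\lambda^3$ meets every orbit. It is the epigraph of a strictly convex function with the origin removed. This proves (a).

For every constant $C$, the function
\[G_0:=|\xi_2|^2\,\xi_1^{-1/3}+|\xi_3|^2\,\xi_1^{-2/3}-C\,\xi_1^{2/3}\]
satisfies $G_0\circ\gamma=\lambda^2G_0$. The Hessian of the sum of the first two terms is positive definite on $\ker\di\xi_1$, and that of $-\xi_1^{2/3}$ is a positive multiple of $\di\xi_1^2$. Since $Q/\Gamma$ is compact, (b) holds for $C$ large.

For $v=(a,b)$ we have $(\omega_0+\langle\xi,c\rangle)(v,Jv)=q_\xi(a)+q_\xi(b)$, where
\begin{align*}
q_\xi(a)&=a_1^2+4\xi_1|a_2|^2+4a_1\mathrm{Re}(\xi_2\bar a_2)\\
&\ge\bigl(a_1+2\,\mathrm{Re}(\xi_2\bar a_2)\bigr)^2+4(\xi_1-|\xi_2|^2)\,|a_2|^2.
\end{align*}
As $\xi_1>|\xi_2|^2$ on $Q$, this proves (c).
\end{proof}

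Theorem~\ref{cut} now provides a K\"ahler manifold $(Y,\omega)$ of dimension $n$, with $\gamma^*\omega=\lambda^2\omega$ and $\pi_1(Y)\simeq\mZ^6$. Our next aim is to kill this group. The involution $-1$ of $X$ has an obvious lift to $Y$, but this lift fixes entire fibres, which are not compact. We therefore twist it by an element of $\mT$.

Let $\tau\in\mT$ be the class of $\frac12\in K\subset\ft$. It has order $2$, and $A\tau=\tau$ by the congruence imposed on $u$. The involution
\[\iota(a,b,t):=(-a,-b,t+\tau)\]
of $N$ commutes with $\mT$ and with $\gamma$, and preserves $\vartheta$ and $\omega_0$. It thus induces a holomorphic involution of $Y$, still denoted by $\iota$, which commutes with $\gamma$ and preserves $\omega$ and $\mu$.

\begin{lemma}\label{fix}
The involution $\iota$ has fixed points in the fibre of $Y$ over each $2$-torsion point of $X$. Every connected component of its fixed point set is compact.
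\end{lemma}

\begin{proof}
All fixed points lie over $2$-torsion points. If $2a,2b\in\cO$, then \eqref{law} and the symmetry of $\times$ give
\[(-2a,-2b,0)(a,b,t)=(-a,-b,t).\]
Hence $\iota$ acts as $\tau$ on the fibre $V$ over $(a,b)$. This action fixes the points over the vertices of $P$, and has no fixed point over $P^\circ$. In the chart around a fixed point, it changes the signs of some of the coordinates $z_j$ and leaves the other coordinates unchanged. Therefore each component of the fixed set in $V$ is the preimage under $\mu$ of a proper face of $P$, and these faces are compact.
\end{proof}

Let $\pi\colon\widehat Y\to Y$ be the blow-up of the fixed point set of $\iota$. Since $\iota$ acts by $-1$ on the normal bundle of this set, the fixed point set of its lift to $\widehat Y$ is the exceptional divisor. Hence $\wM:=\widehat Y/\iota$ is a complex manifold. The map $\mu$ induces a proper equivariant map $\wM\to P$, so
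\[M:=\wM/\Gamma\]
is a compact complex manifold of dimension $n$.

\begin{proposition}\label{kummer}
The manifold $\wM$ is simply connected, and carries a K\"ahler form $\widetilde\omega$ with $\gamma^*\widetilde\omega=\lambda^2\widetilde\omega$.
\end{proposition}

\begin{proof}
We have $\pi_1(\widehat Y)\simeq\pi_1(Y)\simeq\pi_1(X)$, so the universal covering of $\widehat Y$ is the pull-back of $K_\mR\oplus K_\mR\to X$. The manifold $\wM$ is the quotient of this covering by a properly discontinuous action of the group of maps $v\mapsto\pm v+l$, with $l\in\cO\oplus\cO$. By Armstrong's theorem \cite{ar}, $\pi_1(\wM)$ is the quotient of this group by the subgroup generated by the elements with a fixed point. According to Lemma~\ref{fix}, every element $v\mapsto-v+l$ has a fixed point. These elements generate the group, so $\pi_1(\wM)$ is trivial.

We construct the K\"ahler form first on $\widehat Y$, following \cite{ovv}. The components of the exceptional divisor are compact and fall into finitely many $\Gamma$-orbits. Let $D$ be the union of a set of representatives. The curvature of a suitable Hermitian metric on the line bundle associated with $-D$ is a closed $\iota$-invariant $(1,1)$-form $\eta$ with compact support, which is positive on the fibres of $\pi|_D$ and vanishes near the other components. For $\varepsilon>0$, the locally finite sum
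\[\widehat\omega:=\pi^*\omega+\varepsilon\sum_{k\in\mZ}\lambda^{-2k}(\gamma^k)^*\eta\]
is closed and $\iota$-invariant, and satisfies $\gamma^*\widehat\omega=\lambda^2\widehat\omega$. The form $\pi^*\omega$ is semi-positive, and its kernel consists of the vectors tangent to the fibres of $\pi$. Hence, for $\varepsilon$ close to $0$, the form $\widehat\omega$ is positive on a compact set meeting all orbits, and thus everywhere.

Away from the branch divisor, $\widehat\omega$ descends to a K\"ahler form on $\wM$. Near a point of the exceptional divisor, we choose coordinates $(s,z)$ with $\iota(s,z)=(-s,z)$, and an $\iota$-invariant potential $\phi$ of $\widehat\omega$. For $\delta>0$ close to $0$, the function $\phi-\delta(|s^2|^2+|z|^2)$ is plurisubharmonic near that point. Hence $\phi$ descends to a continuous strictly plurisubharmonic function of the coordinates $(s^2,z)$ of $\wM$. Two such local potentials differ by a pluriharmonic function.

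We now use the smoothing lemma of Richberg and Varouchas \cite{va}: a continuous strictly plurisubharmonic function on an open set $O\subset\mC^n$ can be modified on a compact subset of $O$ so that it remains continuous and strictly plurisubharmonic, remains smooth where it was smooth, and becomes smooth near any prescribed compact subset of $O$. We apply it successively in finitely many relatively compact charts which cover the image of $D$, each being disjoint from its translates under $\Gamma\setminus\{1\}$. At each step, if $h$ denotes the compactly supported correction, we add $\sum_k\lambda^{-2k}h\circ\gamma^k$ to all local potentials. After the last step the potentials are smooth, and they define the required form $\widetilde\omega$.
\end{proof}

The remaining properties of $M$ all come from one family of foliation cycles, in the sense of D. Sullivan \cite{su}. Let $e:=(1,0)\in K_\mR$, and let $E_1$, $E_2$ be the vector fields on $N$ induced by the left-invariant vector fields with values $(e,0,0)$ and $(0,e,0)$ at the identity. They are horizontal, they commute because $e\times e=0$, and $\gamma_*E_j=\lambda E_j$. The Haar probability measure $\di m$ on $N$ is preserved by $\gamma$ and by the flows of $E_1$ and $E_2$. We define a current $S$ on $N$ by
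\[S(\beta):=\int_N\beta(E_1,E_2)\,\di m,\qquad\text{for all }\beta\in\Omega^2(N).\]
For every $1$-form $\zeta$ we have $\di\zeta(E_1,E_2)=E_1(\zeta(E_2))-E_2(\zeta(E_1))$, so $S$ is closed. Moreover, $\gamma_*S=\lambda^2S$.

Since $\iota$ acts freely on $N\times P^\circ$, the natural map $N\times P^\circ\to\wM$ is a local biholomorphism. For $\xi\in P^\circ$, we denote by $j_\xi\colon N\to\wM$ its restriction to $N\times\{\xi\}$. Then
\begin{equation}\label{jxi}
\gamma\circ j_\xi=j_{\gamma\xi}\circ\gamma.
\end{equation}

\begin{lemma}\label{cycle}
$(i)$ For every $\xi\in P^\circ$, the compact set $j_\xi(N)$ is a union of immersed complex curves.

$(ii)$ The class $\sigma\in H_2(\wM,\mR)$ of $(j_\xi)_*S$ does not depend on $\xi$, and $\gamma_*\sigma=\lambda^2\sigma$.

$(iii)$ Every closed $2$-form $\omega'$ taming $J$ on $\wM$ satisfies $\langle[\omega'],\sigma\rangle>0$. In particular, $\sigma\neq0$.
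\end{lemma}

\begin{proof}
By the definition of the complex structure on horizontal vectors, $JE_1=E_2$ on $N\times P^\circ$. Hence the orbits of the $\mR^2$-action generated by $E_1$ and $E_2$ are complex curves, which proves $(i)$. The maps $j_\xi$ are homotopic to each other, since $P^\circ$ is connected, so $(ii)$ follows from \eqref{jxi}. Finally, $\langle[\omega'],\sigma\rangle$ is the integral of the positive function $\omega'(E_1,JE_1)$. This applies in particular to $\omega'=\widetilde\omega$.
\end{proof}

We have thus reached the main result of the paper.

\begin{theorem}\label{main}
Let $n\ge6$ and let $K$ be a cubic field with exactly one real place. There exists a compact complex manifold $(M,J)$ of dimension $n$ with the following properties.

$(i)$ The fundamental group of $M$ is $\mZ$, and $M$ carries a strict lcK structure.

$(ii)$ All lcK structures on $M$, and more generally all lcs forms taming $J$, have the same Lee class. The homothety factor of a generator of $\pi_1(M)$ is an algebraic unit generating $K$. Every lcK structure on a compact complex manifold bimeromorphic to $M$ has this same factor.

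$(iii)$ $M$ contains no global strongly pseudoconvex hypersurface.

$(iv)$ $M$ is not related to any classical manifold. In particular, no deformation and no bimeromorphic model of $M$ contains a global spherical shell or carries an lcK metric with potential.

For fixed $n$ and varying $K$, one obtains infinitely many pairwise unrelated manifolds.
\end{theorem}

\begin{proof}
Let $M$ be the manifold constructed above. Assertion $(i)$ is Proposition~\ref{kummer}.

$(ii)$ An lcs form taming $J$ on $M$ gives a closed taming form $\omega'$ on $\wM$, with $\gamma^*\omega'=\kappa\,\omega'$ for some $\kappa>0$. By Lemma~\ref{cycle},
\[\kappa\,\langle[\omega'],\sigma\rangle=\langle[\omega'],\gamma_*\sigma\rangle=\lambda^2\langle[\omega'],\sigma\rangle\neq0,\]
whence $\kappa=\lambda^2$. This number is a unit greater than $1$, so it is irrational and generates the real image of $K$.

For the bimeromorphic statement, we average the currents $(j_\xi)_*S$ with respect to a smooth probability density with compact support in $P^\circ$. The result is a smooth, closed, non-zero positive $(n-1,n-1)$-form $\Psi$ with compact support on $\wM$, which is Poincar\'e dual to $\sigma$. Thus $\gamma_*\Psi-\lambda^2\Psi$ is the differential of a form with compact support.

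If $M'$ is bimeromorphic to $M$, there is a compact complex manifold $M''$ with modifications onto $M$ and $M'$, and these induce isomorphisms of fundamental groups. Let $\omega'$ be a K\"ahler form on $\wM'$ with $\gamma^*\omega'=\kappa\,\omega'$. We pull back $\omega'$ and $\Psi$ to $\wM''$, where $\omega'$ is semi-positive, and positive on a dense open set. Then $I:=\int_{\wM''}\omega'\wedge\Psi$ is positive, and Stokes' theorem gives
\[\kappa I=\int_{\wM''}\omega'\wedge\gamma_*\Psi=\lambda^2I.\]

$(iii)$ Assume that $\Sigma\subset M$ is a global strongly pseudoconvex hypersurface. It is co-oriented by its Levi form and does not disconnect $M$. The intersection number with $\Sigma$ is therefore a surjection $\pi_1(M)\to\mZ$, hence an isomorphism. It follows that $\Sigma$ lifts to a compact hypersurface which divides $\wM$ into two domains, each being a neighbourhood of one of the two ends. Let $W$ be the one whose boundary is strongly pseudoconvex.

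By \eqref{jxi}, we have $j_{\gamma^k\xi}(N)=\gamma^kj_\xi(N)$, and these compact sets tend to the two ends as $k\to\pm\infty$. We can thus find $\xi',\xi''\in P^\circ$ with $j_{\xi'}(N)\subset W$ and $j_{\xi''}(N)\not\subset W$. Let $\xi$ be the first point of the segment from $\xi'$ to $\xi''$ for which $j_\xi(N)\not\subset W$. Then $j_\xi(N)$ is contained in $\overline W$ and meets $\partial W$ at some point $x$. By Lemma~\ref{cycle}$(i)$, there is an immersed complex curve through $x$ contained in $\overline W$. A strictly plurisubharmonic local defining function of $W$ restricts to this curve as a strictly subharmonic function with a maximum at $x$, which is impossible.

$(iv)$ By Lemma~\ref{cycle}, $\lambda^2$ is an eigenvalue of $\gamma_*$ on $H_2(\wM,\mC)$. Hence $\cE(M)$ contains the class of $\log\lambda$, and Lemma~\ref{invariant} applies.

Finally, every non-zero power of $\lambda$ generates the real image of $K$, so non-isomorphic fields give distinct classes $\log\lambda$ in $\mR^*/\mQ^*$. There are infinitely many such fields, whereas each set $\cE(M)$ is finite. The last assertion thus follows from Lemma~\ref{invariant}$(i)$.
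\end{proof}

\begin{remark}
The quotient $Y/\Gamma$, before the Kummer construction, is itself a compact lcK manifold, with fundamental group $(\cO\oplus\cO)\rtimes\mZ$ and first Betti number $1$. The proof of $(ii)$ shows that its Lee class is also unique. The bound $n\ge6$ comes from the three complex dimensions of $X$ and the three conjugates of $u$. We do not know whether a compact lcK manifold of dimension $3$, $4$ or $5$ with fundamental group $\mZ$ can have a unique Lee class.
\end{remark}

We conclude with the case where $X$ is a point, so that the K\"ahler covering is toric. Compact quotients of toric manifolds by groups of units, generalizing the Inoue--Hirzebruch surfaces, were constructed as complex manifolds by G. K. Sankaran \cite{sa}. LcK metrics on toric Kato manifolds, for which the group is $\mZ$, were studied by N. Istrati, A. Otiman, M. Pontecorvo and M. Ruggiero \cite{iopr}, building on the work of M. Brunella \cite{br}. Theorem~\ref{cut} does not require a spherical shell, and applies to groups of any rank.

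\begin{theorem}\label{second}
For all integers $n\ge3$ and $2\le r\le n-1$, there exists a compact strict lcK manifold of dimension $n$ with fundamental group $\mZ^r$, whose universal covering is a toric K\"ahler manifold. For $r=2$ it is not related to any classical manifold.
\end{theorem}

\begin{proof}
Let $L$ be a totally real field of degree $r+1$, with ring of integers $\cO_L$. We write $u_0,\dots,u_r$ for the images of $u\in L$ under the real embeddings. Let $\Gamma\simeq\mZ^r$ be the group of totally positive units. It acts on $\Lambda:=\cO_L\oplus\mZ^{n-r-1}$, by multiplication on the first summand and trivially on the second. We take for $X$ a point, so that $N=\mT$ and condition (c) is empty, and we set $\chi(u):=u_0^2$.

In the coordinates $(\xi_0,\dots,\xi_r,\xi')\in\mR^{r+1}\oplus\mR^{n-r-1}$ on $\ft^*$ given by the embeddings, the action \eqref{act} reads
\[\xi_0\mapsto u_0\xi_0,\qquad\xi_j\mapsto u_0^2u_j^{-1}\xi_j\quad(1\le j\le r),\qquad\xi'\mapsto u_0^2\,\xi'.\]
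Let $\cU:=\{\xi_1>0,\dots,\xi_r>0\}$. A unit $u$ translates $(\log\xi_1,\dots,\log\xi_r)$ by the vector with components $-\log u_j-2\sum_{l=1}^r\log u_l$. These vectors form a lattice in $\mR^r$, by Dirichlet's theorem. Hence $\Gamma$ acts freely and properly on $\cU$, and cocompactly on the variables $\xi_1,\dots,\xi_r$.

The function $f:=(\xi_1\cdots\xi_r)^{2/(2r+1)}$ satisfies $f\circ u=\chi(u)f$. Its Hessian with respect to $\xi_1,\dots,\xi_r$ is negative definite, because the exponents are positive and their sum is less than $1$. The function $h:=(\xi_0^4+|\xi'|^2)^{1/2}$ is convex and satisfies $h\circ u=\chi(u)h$. Therefore
\[Q:=\{\xi\in\cU\ |\ h(\xi)\le f(\xi)\}\]
is convex and invariant, and $Q/\Gamma$ is compact. Along a segment contained in $\partial Q$, the function $h=f$ would be both convex and concave, so $\xi_1,\dots,\xi_r$ would be constant. The strictly convex function $\xi_0^4+|\xi'|^2$ of the remaining variables would then be constant too, which is impossible. This proves (a). As in Lemma~\ref{data}, condition (b) is satisfied by
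\[G_0:=\xi_0^2+\frac{|\xi'|^2}{f}-Cf\]
for $C$ large. By Theorem~\ref{cut}, $V/\Gamma$ is a compact strict lcK manifold of dimension $n$ with fundamental group $\Gamma$. The last assertion follows from Lemma~\ref{invariant}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akmw} D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{ab} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. \textbf{9} (1998), 641--651.

\bibitem{acgt} V. Apostolov, D. Calderbank, P. Gauduchon, C. T\o nnesen-Friedman, \emph{Hamiltonian $2$-forms in K\"ahler geometry, II. Global classification}, J. Differential Geom. \textbf{68} (2004), 277--345.

\bibitem{ad} V. Apostolov, G. Dloussky, \emph{On the Lee classes of locally conformally symplectic complex surfaces}, J. Symplectic Geom. \textbf{16} (2018), 931--958.

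\bibitem{ar} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem{br} M. Brunella, \emph{Locally conformally K\"ahler metrics on Kato surfaces}, Nagoya Math. J. \textbf{202} (2011), 77--81.

\bibitem{cls} D. Cox, J. Little, H. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics \textbf{124}, Amer. Math. Soc., 2011.

\bibitem{de} T. Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France \textbf{116} (1988), 315--339.

\bibitem{go} G. Gentili, A. Otiman, \emph{On the existence of special Hermitian metrics on lcK manifolds}, arXiv:2612.03955.

\bibitem{gu} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. \textbf{40} (1994), 285--309.

\bibitem{io} N. Istrati, A. Otiman, \emph{De Rham and twisted cohomology of Oeljeklaus--Toma manifolds}, Ann. Inst. Fourier \textbf{69} (2019), 2037--2066.

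\bibitem{iopr} N. Istrati, A. Otiman, M. Pontecorvo, M. Ruggiero, \emph{Toric Kato manifolds}, J. \'Ec. polytech. Math. \textbf{9} (2022), 1347--1395.

\bibitem{k1} M. Kato, \emph{Compact complex manifolds containing ``global'' spherical shells, I}, Proc. Internat. Symp. Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978, 45--84.

\bibitem{k2} M. Kato, \emph{Compact complex surfaces containing global strongly pseudoconvex hypersurfaces}, T\^ohoku Math. J. \textbf{31} (1979), 537--547.

\bibitem{le} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{mmp} F. Madani, A. Moroianu, M. Pilca, \emph{LcK structures with holomorphic Lee vector field on Vaisman-type manifolds}, arXiv:1905.07300.

\bibitem{ot} K. Oeljeklaus, M. Toma, \emph{Non-K\"ahler compact complex manifolds associated to number fields}, Ann. Inst. Fourier \textbf{55} (2005), 161--171.

\bibitem{ogt} K. Oguiso, T. T. Truong, \emph{Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015), 361--385.

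\bibitem{book} L. Ornea, M. Verbitsky, \emph{Principles of locally conformally K\"ahler geometry}, Progress in Mathematics \textbf{354}, Birkh\"auser, 2024.

\bibitem{ovl} L. Ornea, M. Verbitsky, \emph{Lee classes on LCK manifolds with potential}, Tohoku Math. J. \textbf{76} (2024), 105--125.

\bibitem{ovb} L. Ornea, M. Verbitsky, \emph{Balanced metrics and Gauduchon cone of locally conformally K\"ahler manifolds}, arXiv:2407.04623.

\bibitem{ovv} L. Ornea, M. Verbitsky, V. Vuletescu, \emph{Blow-ups of locally conformally K\"ahler manifolds}, Int. Math. Res. Not. (2013), 2809--2821.

\bibitem{psy} C. Pan, L. Sheng, H. You, \emph{Weight-degree positivity for strict locally conformally K\"ahler manifolds}, arXiv:2612.01497.

\bibitem{sa} G. K. Sankaran, \emph{Higher-dimensional analogues of Inoue--Hirzebruch surfaces}, Math. Ann. \textbf{276} (1987), 515--528.

\bibitem{su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

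\bibitem{ts} K. Tsukada, \emph{Holomorphic forms and holomorphic vector fields on compact generalized Hopf manifolds}, Compositio Math. \textbf{93} (1994), 1--22.

\bibitem{v} I. Vaisman, \emph{Generalized Hopf manifolds}, Geom. Dedicata \textbf{13} (1982), 231--255.

\bibitem{va} J. Varouchas, \emph{Stabilit\'e de la classe des vari\'et\'es k\"ahl\'eriennes par certains morphismes propres}, Invent. Math. \textbf{77} (1984), 117--127.

\end{thebibliography}

\end{document}
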